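\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\Chow}{\mathbf{Chow}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\gm}{\mathrm{gm}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tw}[1]{\langle #1\rangle}

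\begin{document}
\title[Morphic cohomology and the motivic $t$-structure]
{Morphic cohomology of singular varieties and the motivic $t$-structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the motivic $t$-structure over $\C$ exists if and only if Chow motives are finite-dimensional and the map $L^qH^q(Z)\to H^q(Z)$ from morphic to singular cohomology is rationally surjective for all projective varieties $Z$, singular ones included. Thus the vanishing conjectures of Beilinson--Soul\'e and Murre follow from finite-dimensionality and an existence statement for families of cocycles. We also show that surjectivity for affine varieties, with no other hypothesis, implies Suslin's conjecture, and that Suslin's conjecture and finite-dimensionality imply Voevodsky's nilpotence conjecture.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the comparison between semi-topological and topological cohomology. The morphic cohomology $L^qH^n$ of \cite{FL1} is the semi-topologization of motivic cohomology \cite{FW}, a construction that Krishna--Park \cite{KP} and Heller \cite{He} carried over to motivic homotopy theory. The central problem about it is \emph{Suslin's conjecture} (see \cite{FHW}): for a smooth variety $X$, the cycle map $L^qH^n(X)\to H^n(X,\Z)$ is bijective for $n\le q$ and injective for $n=q+1$.

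Beilinson \cite{Be} proved that one part of this conjecture, rational surjectivity for smooth projective varieties, is equivalent to Grothendieck's standard conjectures. He also deduced the standard conjectures from a second hypothesis, the existence of the \emph{motivic $t$-structure}. This means a non-degenerate $t$-structure on geometric motives for which the tensor product and the Betti realization are $t$-exact. The second hypothesis contains the conjectures of Bloch--Beilinson--Murre and of Beilinson--Soul\'e. Hanamura's conditional construction of the $t$-structure \cite{Ha} assumes Murre's conjectures and a generalized Beilinson--Soul\'e vanishing, in addition to the standard conjectures.

We show that no vanishing of cycle groups need be assumed beyond Kimura's finite-dimensionality, provided one admits singular varieties. We say that a variety $Z$ \emph{satisfies} (S) if, for every $q\ge0$, the group $H^q(Z,\Q)$ is spanned by the slant products
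\[
\cl(\xi)/\gamma,\qquad \xi\in H^{2q}_{\mathcal M}(Z\times T,\Q(q)),\quad \gamma\in H_q(T,\Q),
\]
where $T$ runs over all varieties. After a review of motives in \S\ref{sec:rec}, we see in \S\ref{sec:morphic} that (S) is the surjectivity of $L^qH^q(Z)_\Q\to H^q(Z,\Q)$. In \S\ref{sec:kill} and \S\ref{sec:t} we prove:

\begin{thm}\label{thm:1}
The following are equivalent.
\begin{enumerate}
\item The motivic $t$-structure exists on $\DM_\gm(\C,\Q)$.
\item All Chow motives over $\C$ are finite-dimensional, and every complex projective variety satisfies {\rm(S)}.
\item All Chow motives over $\C$ are finite-dimensional, and every complex variety satisfies {\rm(S)}.
\end{enumerate}
\end{thm}

For instance, given finite-dimensionality, the Beilinson--Soul\'e conjecture in characteristic zero follows if each $H^q(Z,\Q)$, $Z$ projective, is spanned by the classes $\mathrm{ch}_q(E)/\gamma$ of families $E$ of vector bundles on $Z$. To prove (2)$\Rightarrow$(1), we kill a homologically trivial higher cycle on a singular projective variety without losing any homology. Condition (S) then makes the cycle factor through varieties of controlled dimension, and an induction shows that it is zero in the required range.

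Suslin and Voevodsky \cite{SV} used singular schemes to deduce the Beilinson--Lichtenbaum conjecture from a surjectivity statement. In \S\ref{sec:Suslin} we obtain a semi-topological counterpart, in which finite-dimensionality plays no role:

\begin{thm}\label{thm:2}
If every complex affine variety satisfies {\rm(S)}, then Suslin's conjecture holds, with integral coefficients, for all smooth complex varieties.
\end{thm}

In \S\ref{sec:nil} we draw a further consequence of Suslin's conjecture itself:

\begin{thm}\label{thm:3}
Suslin's conjecture and the finite-dimensionality of Chow motives over $\C$ imply Voevodsky's conjecture \cite{V2} that every numerically trivial cycle on a smooth complex projective variety is smash-nilpotent.
\end{thm}

These theorems relate open conjectures and do not settle any of them. We do not know whether finite-dimensionality can be omitted from Theorem \ref{thm:1}(2).

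\emph{Conventions and notations:} A variety is a reduced quasi-projective $\C$-scheme, possibly reducible. Coefficients are rational unless stated otherwise. We write $M\tw{c}=M(c)[2c]$ and $M\{c\}=M(c)[c]$. Truncations are indexed homologically, and colimits are homotopy colimits. A morphism of varieties and the induced morphism of motives have the same name.

\section{Recollection of motives}\label{sec:rec}

We collect what we need from \cite{V1}, \cite{CD}, \cite{Bo} and \cite{A}.

\subsection{Mixed motives}\label{sec:mixed}
Let $\DM^\eff\subset\DM$ be the stable $\infty$-categories of effective motives and of all motives over $\C$. The category $\DM_\gm$ of compact objects is rigid. Every variety $Z$ has a compact effective motive $M(Z)$, and $H^a_{\mathcal M}(Z,\Q(b))=\Hom(M(Z),\Q(b)[a])$. The functor $M$ is $\A^1$-invariant and monoidal. It takes abstract blow-up squares to push-outs, and quotients by finite groups to coinvariants. Chow motives form a full subcategory of $\DM_\gm$, and for two of them
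\begin{equation}\label{eq:neg}
\Hom(R,R'[w])=0\qquad\text{if } w>0.
\end{equation}

We call a motive \emph{connective} if it is effective and its homology sheaves vanish in negative degrees. Connective motives include $M(U)$ for smooth $U$, and are stable under colimits, extensions and $M\mapsto M\{1\}$.

The Betti realization is monoidal and preserves colimits. We denote its homology by $H_i(M)$. For compact $M$ this carries a functorial mixed Hodge structure \cite{Hu}, which is pure of weight $-i$ when $M$ is a Chow motive. A morphism is \emph{homologically trivial} if it is zero on $H_*$. By weights, every morphism $R[w]\to R'$ with $R,R'$ Chow motives and $w\ne0$ is homologically trivial.

\subsection{Cells}
A \emph{cell of weight $w$} is an object $R[w]$, where $R$ is a Chow motive. We say that $N$ is \emph{built from} some objects if it is a finite iterated extension of them. Every compact (effective) motive is built from (effective) cells \cite{Bo}. By \eqref{eq:neg}, the cells can be reordered by weight. This gives, for each $w$, a triangle $N_{\le w}\to N\to N_{\ge w+1}$, whose ends are built from the cells of the indicated weights. An extension of cells of equal weight splits, and we write $N_w[w]$ for the sum of the cells of weight $w$.

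Let $\Chow_{\le d}$ be the class of direct summands of the motives of smooth projective varieties of dimension at most $d$. It is stable under $R\mapsto R^\vee\tw d$.

\begin{lem}\label{lem:cells}
Let $T$ be a variety of dimension at most $m$.
$(1)$ $M(T)$ is built from objects $M(Y)\{b\}[a]$, where $Y$ is connected, smooth and projective, $a,b\ge0$ and $\dim Y+a+b\le m$. In particular it is connective.
$(2)$ $M(T)^\vee\tw m$ is connective, and it is built from cells $R[w]$ with $R\in\Chow_{\le m-w}$.
\end{lem}

\begin{proof}
For smooth $T$, Part (1) holds with $a=0$, by the Gysin triangles of a normal crossing compactification. In general, let $F$ be the singular locus and $\tilde F$ its preimage in a resolution $\tilde T$. Use the triangle $M(\tilde T)\oplus M(F)\to M(T)\to M(\tilde F)[1]$ and induction on the dimension. For (2), the twisted dual of an object in (1) is
\[
M(Y)\tw c[b-a]=M(Y)\{c\}[c+b-a],\qquad c=m-b-\dim Y\ge a.
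\]
It is connective, and $M(Y)\tw c\in\Chow_{\le m-b}\subset\Chow_{\le m-(b-a)}$.
\end{proof}

\subsection{Pure motives}\label{sec:pure}
A Chow motive $P$ is \emph{pure of degree $k$} if $H_i(P)=0$ for $i\ne k$. It is \emph{divisible} if $P\tw{-1}$ is effective.

In this subsection we assume the standard conjectures and finite-dimensionality. Then homological motives are graded by degree and form a semisimple category \cite{Ja}. Homologically trivial endomorphisms of Chow motives are nilpotent \cite{Ki}, so idempotents and isomorphisms lift. We use the following consequences freely. A morphism of Chow motives that is injective (surjective) on homology is split injective (surjective). Every Chow motive is a finite sum of indecomposable ones, and these are pure. A morphism from an indecomposable Chow motive to a Chow motive is either homologically trivial or split injective. In particular, an indecomposable effective Chow motive is a summand of $M(X)$ for some connected $X$.

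\begin{lem}\label{lem:pure}
Let $P$ be effective and pure of degree $k$.
$(1)$ We have $P\in\Chow_{\le k}$. Hence $P^\vee\tw k$ is effective and pure of degree $k$. It is divisible if and only if $P$ is.
$(2)$ If $P\in\Chow_{\le d}$ and $k>d$, then $P$ is divisible.
\end{lem}

\begin{proof}
Let $P$ be a summand of $M(X)$. By the weak Lefschetz theorem, there is a smooth $Y\subset X$ of dimension at most $k$ such that $M(Y)\to P$ is surjective on homology. This map splits, so $P\in\Chow_{\le k}$. If $P$ is divisible, then $P\tw{-1}\in\Chow_{\le k-2}$, so $P^\vee\tw{k-1}$ is effective. The converse follows by symmetry. In (2), the motive $P^\vee\tw d$ is effective of degree $2d-k\le d-1$. It therefore lies in $\Chow_{\le d-1}$, and so does its twisted dual $P\tw{-1}$.
\end{proof}

\section{Morphic cohomology of singular varieties}\label{sec:morphic}

We express morphic cohomology through motives and extract a dimension bound from (S).

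\subsection{From presheaves to varieties}
Presheaves are taken on smooth affine varieties. For a presheaf of spaces $\sX$, put
\[
M(\sX)=\operatorname*{colim}_{U\to\sX}M(U),\qquad |\sX|=\operatorname*{colim}_{U\to\sX}U^{an}.
\]
Let $\bL$ be the monoidal, colimit-preserving functor from presheaves of complexes of abelian groups to $\DM^\eff$ with $\bL\Z[U]=M(U)$. Its right adjoint is fully faithful, because transfers may be forgotten for rational \'etale motives \cite[Appendix B]{Ay}. Hence a connective motive $M$ equals $\bL C$, where $C(U)=\tau_{\ge0}\mathrm{RHom}(M(U),M)$.

We regard a presheaf $C$ of non-negatively graded complexes as a presheaf of simplicial abelian groups. The functor $|-|$ preserves colimits and finite products. So $|C|$ is a simplicial abelian group, $|\Z[\sX]|=\Z[|\sX|]$, and
\begin{equation}\label{eq:real}
\pi_m|C|\otimes\Q=H_m(\bL C).
\end{equation}

\begin{lem}\label{lem:approx}
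For every presheaf of spaces $\sX$, the motive $M(\sX)$ is a filtered colimit of motives of affine varieties.
\end{lem}

\begin{proof}
We may assume that $\sX$ is obtained by attaching finitely many discs $U\times D^n$. Put $\Sing(Z)(U)=\Hom(U\times\Delta^\bullet,Z)$, where $\Delta^\bullet$ is the algebraic simplex. By $\A^1$-invariance there is a natural map $M(\Sing Z)\to M(Z)$. We construct inductively an affine variety $Z$ and a map $\sX\to\Sing Z$ inducing $M(\sX)\simeq M(Z)$.

Suppose this is done for $\sX$, and attach a disc along $U\times S^{n-1}\to\sX$. By simplicial approximation, the composite to $\Sing Z$ is represented by a simplicial map $K\to\Sing(Z)(U)$, where $K$ is a subdivision of the boundary of the $n$-simplex. This is a morphism $U\times K_{\rm alg}\to Z$, where $K_{\rm alg}$ is the corresponding union of algebraic simplices. Replacing $Z$ by some $Z\times\A^r$ does not change the homotopy type of $\Sing Z$, so we may assume that this morphism is a closed immersion. Let $K'$ be the cone on $K$, and glue $U\times K'_{\rm alg}$ to $Z$ along $U\times K_{\rm alg}$. The resulting affine variety has the required property, by the Mayer--Vietoris triangles for closed covers.
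\end{proof}

\begin{prop}\label{prop:real}
Let $M$ be a connective motive.
$(1)$ Every class in $H_m(M)$ is in the image of a morphism $M(T)\to M$, where $T$ is an affine variety of dimension at most $m$.
$(2)$ If $M$ is compact, then $M\{1\}$ is a direct summand of the motive of an affine variety.
\end{prop}

\begin{proof}
Write $M=\bL C$ as above. The counit $\Z[C]\to C$ realizes to $\Z[|C|]\to|C|$, which has a section as a map of spaces. By \eqref{eq:real}, the motive of the presheaf of spaces underlying $C$ surjects onto $M$ in homology. Lemma \ref{lem:approx} now gives (1), apart from the bound on $\dim T$. By the basic lemma of Beilinson and Nori \cite[\S2.5]{HM}, an affine variety $T$ of dimension $d$ has a closed subvariety $T'$ of smaller dimension with $H_i(T,T')=0$ for $i\ne d$. As long as $d>m$, we can replace $T$ by $T'$.

For (2), let $\sX$ be the derived tensor product $\G_m\otimes C$, so that $\bL\sX=M\{1\}$. Let $\theta$ be the endomorphism of $\Z[\sX]$ induced by multiplication by $2$ on $\sX$. Let $\Phi$ be the fiber of $\Z[\sX]\to\Z[\sX][(\theta-2)^{-1}]$. We claim that $\bL$ inverts the composite $\Phi\to\Z[\sX]\to\sX$.

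If $C=\Z^r$ is constant, then $M(\sX)=(\Q\oplus\Q\{1\})^{\otimes r}$ and $\theta$ acts on the summands $\Q\{k\}$ by $2^k$, so the claim holds. By sifted colimits it holds for every constant $C$. In general, the composite is the restriction to the diagonal of a map of presheaves in two variables, formed from $(U,U')\mapsto\G_m(U)\otimes C(U')$. For any presheaf $\Psi$ in two variables, $\bL$ of its diagonal restriction is the coend over $U'$ of $M(U')\otimes\bL\Psi(-,U')$. Indeed, both sides preserve colimits and agree on representables. The claim therefore follows from the constant case.

Thus $M\{1\}$ is a summand of $M(\sX)$, and we conclude by compactness and Lemma \ref{lem:approx}.
\end{proof}

\subsection{The cycle map}\label{sec:cycle}

\begin{defn}\label{def:morphic}
For a variety $Z$ and $q\ge0$, let $C^q_Z$ be the presheaf $U\mapsto\tau_{\ge0}R\Gamma_{\rm cdh}(Z\times U,\Z(q)[2q])$. We put $L^qH^n(Z)=\pi_{2q-n}|C^q_Z|$.
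\end{defn}

Semi-topologization computes the realization $|-|$ (see \cite{He}, \cite{AH}). So we have semi-topologized the motivic Eilenberg--MacLane space $K(\Z(q),2q)$, extended to singular varieties by cdh descent. For smooth $Z$ this is the usual morphic cohomology, by \cite[Corollary 3.5]{FW}.

The motive $E^q(Z):=\bL C^q_Z$ is the connective cover of the internal Hom from $M(Z)$ to $\Q\tw q$ in $\DM^\eff$. Thus there is a map
\begin{equation}\label{eq:E}
E^q(Z)\to M(Z)^\vee\tw q
\end{equation}
through which every map from a connective motive factors uniquely. If $Z$ is smooth, the internal Hom is already connective, so this holds for maps from all effective motives. By \eqref{eq:real} we have $L^qH^n(Z)_\Q=H_{2q-n}(E^q(Z))$. The \emph{cycle map} to $H^n(Z)$ is the map induced by \eqref{eq:E}.

A class $\xi\in H^{2q}_{\mathcal M}(Z\times T,\Q(q))$ is a morphism $M(T)\to M(Z)^\vee\tw q$, and it acts on homology by $\gamma\mapsto\cl(\xi)/\gamma$. Taking disjoint unions of varieties $T$, we get from Lemma \ref{lem:cells}(1) and Proposition \ref{prop:real}(1):

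\begin{cor}\label{cor:S}
The following are equivalent.
$(1)$ $Z$ satisfies {\rm(S)}.
$(2)$ The map $L^qH^q(Z)_\Q\to H^q(Z)$ is surjective for all $q$.
$(3)$ For each $q$, there are a variety $T$ of dimension at most $q$ and a morphism $M(Z)\to M(T)^\vee\tw q$ that is injective on $H_q$.
\end{cor}

\begin{remk}
For projective $Z$, the original cocycle spaces of \cite{FL1} are formed by group completion from varieties $T$ of cocycles, each with a tautological class $\xi$. So the surjectivity of the original cycle map implies (S). The same holds for families of vector bundles, with $\xi=\mathrm{ch}_q(E)$. Either version may thus serve as the hypothesis of (2)$\Rightarrow$(1) in Theorem \ref{thm:1}. We prove the converse only for Definition \ref{def:morphic}.
\end{remk}

\subsection{A dimension bound}

\begin{prop}\label{prop:bound}
Suppose that $Z$ satisfies {\rm(S)}. Let $R$ be a Chow motive, $j\ge 0$, and let $f:R\to M(Z)$ be injective on $H_j$. Then there is a morphism $g:M(Z)\to N$ such that $gf$ is injective on $H_j$, and $N$ is built from cells $R'[w]$ with $w\ge0$ and $R'\in\Chow_{\le j-w}$.
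\end{prop}

\begin{proof}
Take $M(Z)\to D=M(T)^\vee\tw j$ as in Corollary \ref{cor:S}(3), with the cells of Lemma \ref{lem:cells}(2), and put $N=D_{\ge0}$. The Hodge structure $H_j(R)$ is pure of weight $-j$, while $H_j(D_{\le-1})$ has weights less than $-j$. So their images in $H_j(D)$ meet in zero.
\end{proof}

\begin{cor}[Beilinson]\label{cor:std}
If all smooth projective varieties satisfy {\rm(S)}, then the standard conjectures hold over $\C$.
\end{cor}

\begin{proof}
Apply the proposition to the identity of $M(X)$. By \eqref{eq:neg}, $g$ lifts to $N_0\in\Chow_{\le j}$. Hence, for all $X$ and $j$, there is a correspondence from $X$ to a smooth projective $Y$ of dimension $j$ such that $H^j(Y)\to H^j(X)$ is surjective. This implies the standard conjectures by \cite[\S\S2.2--2.3]{Be}.
\end{proof}

\section{Killing cycles on singular projective varieties}\label{sec:kill}

This section is unconditional. Fix connected smooth projective varieties $X$ and $Y$, and an integer $n\ge0$. Put $d=\dim X$.

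\subsection{Higher cycles as families of zero-cycles}
Let $\Gamma$ be the curve obtained from $\P^1$ by identifying $0$ and $\infty$, so that $M(\Gamma)=\Q\oplus\Q[1]\oplus\Q\tw1$. For $A=Y\times\Gamma^n$, the projections onto $\Q[1]$ give a split surjection $\omega:M(A)\to M(Y)[n]$.

Let $\pi:X^\nu\to X^{(\nu)}$ be the quotient map to the symmetric power. It is split surjective on motives, so $M(X^{(\nu)})$ is a Chow motive. Let $\tr:M(X^{(\nu)})\to M(X)$ be the morphism for which $\tr\circ\pi$ is the sum of the $\nu$ projections.

\begin{lem}\label{lem:family}
Let $x:M(Y)[n]\to M(X)$ be homologically trivial. There are integers $l\ge1$ and $\nu\ge0$, and morphisms of varieties $g_\pm:A\to X^{(\nu)}$, such that $l\,x\omega=\tr\circ(g_+-g_-)$.
\end{lem}

\begin{proof}
By duality, $x\omega$ is a class in $H^{2d}_{\mathcal M}(A\times X,\Q(d))$. On all varieties, the Chern character is a natural multiplicative isomorphism from rational homotopy $K$-theory to motivic cohomology (\cite{Ri}, \cite{Ci}). The class $x$ comes from $K_n(Y\times X)_\Q$. The projection $M(\Gamma)\to\Q[1]$ comes, up to a scalar, from $K_{-1}(\Gamma)=KH_{-1}(\Gamma)=\Z$. Taking products, we see that $x\omega$ is $\mathrm{ch}_d$ of an element of $K_0(A\times X)_\Q$.

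Every vector bundle on $A\times X$ is pulled back from the product of a Grassmannian and a projective space. Hence there is a closed immersion of $A\times X$ into a smooth projective variety $G$, such that some multiple $l\,x\omega$ is the restriction of an integral cycle $\Omega$ of codimension $d$ on $G$. By the moving lemma \cite[Theorem 3.1]{FL2}, a cycle on $G$ is rationally equivalent to one whose support meets properly all subvarieties of complementary dimension and of degree below a given bound. So we may assume that $\Omega=\Omega_+-\Omega_-$, where $\Omega_\pm$ are effective and meet every $\{a\}\times X$ in a finite set.

Let $\tilde A=Y\times(\P^1)^n$. The pull-back of $\Omega_\pm$ to $\tilde A\times X$ is an effective cycle, finite over $\tilde A$. It defines a morphism from $\tilde A$ to a symmetric power of $X$. The value at a point above $a\in A$ is the intersection cycle $(\{a\}\times X)\cdot\Omega_\pm$, which depends only on $a$. As $A$ is seminormal, the morphism descends to a morphism $g_\pm$ on $A$.

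We check that $\tr\circ g_\pm$ is the restriction of $\Omega_\pm$. Both classes have natural lifts to $H^{2d}_W(A\times X,\Q(d))$, where $W=(A\times X)\cap|\Omega_\pm|$. The lifts pull back to the same cycle on $\tilde A\times X$. By the blow-up triangles for $\P^1\to\Gamma$, the kernel of this pull-back is filtered by subquotients of groups $H^{2d-s}_{W'}(A'\times X,\Q(d))$, where $s\ge1$, $A'$ is smooth and $W'$ is finite over $A'$. These groups vanish because $W'$ has codimension at least $d$. So the two lifts agree.

Finally, the two families have the same degree $\nu$, since $x\omega$ is zero on $H_0$.
\end{proof}

A \emph{$\otimes$-ideal} is a class of morphisms in the homotopy category of $\DM_\gm$ that is stable under sums, and under composition and tensor product with arbitrary morphisms.

\begin{lem}\label{lem:Newton}
Let $I$ be a $\otimes$-ideal and let $g_\pm:A\to X^{(\nu)}$ be morphisms of varieties. If $\tr\circ g_+\equiv\tr\circ g_-$ modulo $I$, then $g_+\equiv g_-$ modulo $I$.
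\end{lem}

\begin{proof}
Let $t:M(X^{(\nu)})\to M(X^\nu)$ be the split injection such that $t\pi$ is the sum of all permutations. For a partition $\lambda$ of $\{1,\dots,\nu\}$ into $|\lambda|$ blocks, let $\Delta_\lambda:X^{|\lambda|}\to X^\nu$ be the partial diagonal. By inclusion-exclusion, there are integers $\mu_\lambda$ with
\[
t=\sum_\lambda\mu_\lambda\,\Delta_\lambda\circ\tr^{\otimes|\lambda|}\circ\,\mathrm{diag}.
\]
Indeed, after composition with $\pi$, the morphism indexed by $\lambda$ is the sum over all self-maps of $\{1,\dots,\nu\}$ that are constant on the blocks. Hence $tg_\pm=\sum\mu_\lambda\,\Delta_\lambda\circ(\tr\circ g_\pm)^{\otimes|\lambda|}\circ\mathrm{diag}$, and these two morphisms are congruent.
\end{proof}

\subsection{The gluing construction}
For a morphism $x:M[n]\to P$ in $\DM_\gm$, we write $\hat x:\Q[n]\to M^\vee\otimes P$ for its adjoint.

\begin{prop}\label{prop:kill}
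Let $M$ and $P$ be direct summands of $M(Y)$ and $M(X)$, and let $x:M[n]\to P$ be homologically trivial. There are a Chow motive $\tilde P$, a projective variety $Z$, and morphisms
\[
x':M[n]\to\tilde P,\qquad p:\tilde P\to P,\qquad f:\tilde P\to M(Z)
\]
with the following properties.
$(1)$ $px'=x$ and $fx'=0$.
$(2)$ $f$ is injective on homology.
$(3)$ $\hat x'=\psi\hat x$ for some $\psi:M^\vee\otimes P\to M^\vee\otimes\tilde P$.
\end{prop}

\begin{proof}
Let $I$ be the $\otimes$-ideal generated by $x$. Its elements are homologically trivial. Apply Lemma \ref{lem:family} to the composite $M(Y)[n]\to M[n]\to P\to M(X)$. By Lemma \ref{lem:Newton}, we have $g_+\equiv g_-$ modulo $I$.

Choose an ample line bundle $\sL_0$ on $X^{(\nu)}$. Choose a line bundle $\sL$ on $A$ such that both $\sL\otimes g_\pm^*\sL_0^{-1}$ are very ample. They define closed immersions $h_\pm:A\to\P^m$, which we place in disjoint linear subspaces. The components of $h_\pm:M(A)\to M(\P^m)=\bigoplus_k\Q\tw k$ are the powers of $c_1(\sL)-g_\pm^*c_1(\sL_0)$. So $h_+\equiv h_-$. The closed immersions
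\[
\iota_\pm=(g_\pm,h_\pm):A\to\tilde Z:=X^{(\nu)}\times\P^m
\]
therefore have disjoint images and are congruent modulo $I$.

Let $Z$ be the proper scheme obtained from $\tilde Z$ by identifying these two copies of $A$ \cite[Th\'eor\`eme 5.4]{Fe}. The ample bundle $\sL_0\boxtimes\mathcal O(1)$ restricts to $\sL$ on both copies, so it descends to $Z$. It is ample there, because $\tilde Z\to Z$ is finite and surjective. Thus $Z$ is a projective variety, and we have a triangle
\[
M(A)\xrightarrow{\iota_+-\iota_-}M(\tilde Z)\xrightarrow{f}M(Z).
\]
The first arrow lies in $I$, which gives (2) for $\tilde P=M(\tilde Z)$. Let $x'$ be the restriction of $\iota_+-\iota_-$ to $M[n]$ along a section of $\omega$. Let $p$ be $l^{-1}$ times the composite $M(\tilde Z)\to M(X^{(\nu)})\xrightarrow{\tr}M(X)\to P$. Then (1) holds.

Since $x'\in I$, the morphism $\hat x'$ lies in the $\otimes$-ideal generated by $\hat x$. As $\Q[n]$ is invertible, $\hat x'$ is a sum of morphisms $b\circ(\hat x\otimes a)$, with $a:\Q\to D$ for some object $D$. Each of these equals $b\circ(\mathrm{id}\otimes a)\circ\hat x$. This proves (3).
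\end{proof}

\section{The motivic $t$-structure}\label{sec:t}

Until \S\ref{sec:proof1}, we assume condition (2) of Theorem \ref{thm:1}. By Corollary \ref{cor:std}, the results of \S\ref{sec:pure} apply. We prove the following statement for every $n\in\Z$.

\begin{quote}
$(\mathrm V_n)$: If $M$ and $P$ are pure of degrees $i$ and $j$, and $i+n\ge j$, then every homologically trivial morphism $M[n]\to P$ is zero.
\end{quote}

For $n<0$ this holds by \eqref{eq:neg}.

\subsection{Sorting cells by degree}
If $R$ is pure of degree $k$, we say that the cell $R[w]$ has \emph{degree} $k+w$.

\begin{lem}\label{lem:sort}
Let $n\ge0$ and $j\in\Z$, and assume $(\mathrm V_{n'})$ for all $n'<n$. Let $N$ be built from cells of weights in $[0,n]$. Then there is a triangle $N^+\to N\to N^-$, where $N^+$ (resp.\ $N^-$) is built from direct summands of these cells of degree at least $j$ (resp.\ less than $j$).
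\end{lem}

\begin{proof}
Refine the given filtration of $N$ so that all cells are indecomposable. Suppose that two consecutive cells form an extension $R[w]\to D\to R'[w']$, where $R[w]$ has degree less than $j$ and $R'[w']$ has degree at least $j$. It is classified by a morphism $\partial:R'[w'-1]\to R[w]$. If $\partial$ is homologically trivial, it vanishes by $(\mathrm V_{w'-1-w})$, and we interchange the two cells. Otherwise $w'-1=w$, and $\partial$ is an isomorphism since $R$ and $R'$ are indecomposable. Then $D=0$, and we delete both cells. The process ends after finitely many steps, with the desired triangle.
\end{proof}

\subsection{Factorization through smaller varieties}

\begin{prop}\label{prop:factor}
Let $n\ge0$, and assume $(\mathrm V_{n'})$ for all $n'<n$. Let $M$ and $P$ be indecomposable effective Chow motives of degrees $i$ and $j$, with $i+n\ge j$. Let $x:M[n]\to P$ be homologically trivial. Suppose that
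\begin{equation}\label{eq:hyp}
\Hom(M[n],R)=0\quad\text{for all effective pure $R$ of degree less than $j$.}
\end{equation}
Then there are finitely many morphisms $y_a:M\to R_a$ and $e_a:R_a[n]\to P$ with the following properties.
$(1)$ $R_a$ is divisible, is pure of degree $k_a\ge j-n$, and lies in $\Chow_{\le j-n-1}$.
$(2)$ $e_a$ is homologically trivial.
$(3)$ If $\sum_a e_a\circ y_a[n]=0$, then $x=0$.
\end{prop}

\begin{proof}
Take $x',p,f,\psi$ from Proposition \ref{prop:kill}, and then $g:M(Z)\to N$ from Proposition \ref{prop:bound}. Put $N'=N_{\ge1}[-1]$. We have a triangle
\[
N'\xrightarrow{\partial}N_0\to N,
\]
and $N'$ is built from cells $R[w]$ with $w\ge0$ and $R\in\Chow_{\le j-w-1}$. By \eqref{eq:neg}, $gf$ lifts to $f_0:\tilde P\to N_0$. Since $fx'=0$, we have $f_0x'=\partial y$ for some $y:M[n]\to N'$.

Let $\partial_0:N'_0\to N_0$ be the restriction of $\partial$. The map $H_j(\tilde P)\to H_j(N_0)/\partial_0H_j(N'_0)$ is injective, because $gf$ is injective on $H_j$. So, in homological motives, the degree $j$ part of $\tilde P$ is a direct summand of the cokernel of $\partial_0$. Hence there is an $r:N_0\to P$ such that $r\partial_0$ and $\epsilon:=rf_0-p$ are homologically trivial. With $e=r\partial$ we obtain
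\[
x+\epsilon x'=ey.
\]
The adjoint of the left side is $(1+(\mathrm{id}\otimes\epsilon)\psi)\hat x$. The endomorphism $(\mathrm{id}\otimes\epsilon)\psi$ of the Chow motive $M^\vee\otimes P$ is homologically trivial, hence nilpotent. So $ey=0$ implies $x=0$. It remains to write $ey$ as $\sum e_a\circ y_a[n]$.

By \eqref{eq:neg}, $y$ lifts to $N'_{\le n}$. Let $N^+\to N'_{\le n}\to N^-$ be the triangle of Lemma \ref{lem:sort}. For a cell $R[w]$ of $N^-$, we have $\Hom(M[n],R[w])=0$. This is \eqref{eq:hyp} if $w=0$, and it follows from $(\mathrm V_{n-w})$ if $w\ge1$. Thus $y$ lifts to $N^+$.

The map $N^+_0\to N'$ lifts to $N'_0$ by \eqref{eq:neg}, so the restriction of $e$ to $N^+_0$ is homologically trivial. If $n\ge1$, this restriction vanishes by $(\mathrm V_0)$. For a cell $R[w]$ of $N^+$ with $0<w<n$, we have $\Hom(R[w],P)=0$ by $(\mathrm V_w)$ and \S\ref{sec:mixed}. Therefore, for every $n\ge0$, the restriction of $e$ to $N^+$ factors as
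\[
N^+\to N^+_n[n]\to P.
\]
The second arrow is homologically trivial: we just saw this for $n=0$, and it is automatic for $n\ge1$. Now write $N^+_n=\bigoplus R_a$ with $R_a$ pure. Each $R_a$ has degree at least $j-n$ and lies in $\Chow_{\le j-n-1}$, so it is divisible by Lemma \ref{lem:pure}(2).
\end{proof}

\subsection{The vanishing theorem}

\begin{thm}\label{thm:van}
The statement $(\mathrm V_n)$ holds for all $n$.
\end{thm}

\begin{proof}
We use induction on $n\ge0$. Let $x:M[n]\to P$ be as in $(\mathrm V_n)$. After twisting and decomposing, we may assume that $M$ and $P$ are effective and indecomposable.

\emph{Step 1: the case $i\ge j$.} We use a second induction, on $j$, for effective $M$ and $P$. There is nothing to prove for $j<0$. The induction hypothesis gives \eqref{eq:hyp}, so Proposition \ref{prop:factor} applies. If $k_a<j$, then $n\ge1$ and $y_a=0$ by $(\mathrm V_0)$. So it suffices to show that $e_a=0$ when $k_a\ge j$.

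Suppose first that $P$ is divisible. Then $e_a\tw{-1}$ involves effective motives of degrees $k_a-2\ge j-2$, so it vanishes by induction on $j$. This settles all divisible targets of degree $j$. For arbitrary $P$, consider the transpose
\[
P^\vee\tw j[n]\to R_a^\vee\tw j
\]
of $e_a$. The motive $P^\vee\tw j$ is effective of degree $j$, by Lemma \ref{lem:pure}(1). The target has degree $2j-k_a\le j$, and it is divisible because $R_a\in\Chow_{\le j-1}$. So the transpose vanishes, by induction or by the case just settled.

\emph{Step 2: the case $0<j-i\le n$.} Here $n\ge1$, so $(\mathrm V_0)$ is available. We use induction on $\delta=j-i$, starting from Step 1. Twist so that $M$ and $P$ are effective and not both divisible. If $M$ is divisible, replace $x$ by its transpose $P^\vee\tw j[n]\to M^\vee\tw j$. This does not change $\delta$. By Lemma \ref{lem:pure}(1) and the inequality $i<j$, both new motives are effective, and $P^\vee\tw j$ is not divisible. We may thus assume that $M$ is not divisible.

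The induction on $\delta$ gives \eqref{eq:hyp}, so Proposition \ref{prop:factor} applies again. No $y_a$ is split injective, since $R_a$ is divisible and $M$ is not. Hence every $y_a$ is homologically trivial. If $k_a\le i$, then $y_a=0$ by $(\mathrm V_0)$. If $k_a>i$, then $j-k_a<\delta$, and $e_a=0$ by induction. Therefore $x=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}\label{sec:proof1}

The implication (3)$\Rightarrow$(2) is trivial.

(2)$\Rightarrow$(1). The passage from vanishing to a $t$-structure is as in \cite{Ha}. Let $\mathcal D_{\ge0}$ and $\mathcal D_{<0}$ consist of the objects built from pure cells of non-negative and of negative degree. By Theorem \ref{thm:van}, there are no nonzero maps from the first class to the second. Every object of $\DM_\gm$ is built from cells, so Lemma \ref{lem:sort}, applied after a shift, provides the truncation triangles. We obtain a bounded $t$-structure. By construction, the Betti realization and the tensor product are $t$-exact.

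(1)$\Rightarrow$(3). We recall from \cite[\S\S1.3--1.5]{Be} the following consequences of (1). The Betti realization is conservative, objects of the heart have finite length, and the standard conjectures hold. The motive of a smooth projective variety is a sum of shifts of semisimple objects of the heart. Conservativity shows that a suitable exterior or symmetric power of each summand vanishes. So Chow motives are finite-dimensional, and \S\ref{sec:pure} applies.

Let $Z$ be a variety and $q\ge0$. Let $M(Z)\to N$ be the truncation, for the motivic $t$-structure, to degrees at most $q$. By Lemma \ref{lem:cells}(1) and the Jordan--H\"older theorem, $N$ is built from objects $R\{b\}[a]$, where $R$ is effective and pure of degree $k$, with $a,b\ge0$ and $k+a+b\le q$. For $c=q-k-b\ge a$, we have
\[
(R\{b\}[a])^\vee\tw q=(R^\vee\tw k)\{c\}[c+b-a].
\]
This is connective by Lemma \ref{lem:pure}(1). Hence $N^\vee\tw q$ is connective, and the map $N^\vee\tw q\to M(Z)^\vee\tw q$ factors through $E^q(Z)$. That map is bijective on $H_q$. So the cycle map is surjective, and $Z$ satisfies (S) by Corollary \ref{cor:S}. \qed

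\begin{cor}
Condition $(2)$ of Theorem \ref{thm:1} implies the conjectures of Bloch--Beilinson--Murre over $\C$. It also implies that $H^a_{\mathcal M}(F,\Q(b))=0$ for $a\le0<b$ and every field $F$ of characteristic zero.
\end{cor}

\begin{proof}
For smooth complex varieties, both statements are standard consequences of the $t$-structure \cite[Chapter 21]{A}. The field $F$ is a filtered colimit of smooth $\Q$-algebras, and base change from $\Q$ to $\C$ is injective on rational motivic cohomology.
\end{proof}

\section{Suslin's conjecture}\label{sec:Suslin}

In this section we assume only that all affine varieties satisfy (S).

\subsection{A stable form of (S)}

\begin{lem}\label{lem:stable}
Let $M$ be a compact motive such that $M\{c\}$ is connective for some $c$, and let $q\ge0$. Then every class in $H_q(M^\vee\tw q)$ is in the image of a morphism $D\to M^\vee\tw q$ with $D$ effective.
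\end{lem}

\begin{proof}
By Proposition \ref{prop:real}(2), we may increase $c\ge0$ so that $M\{c\}$ is a summand of $M(Z)$ with $Z$ affine. Condition (S) in degree $q+c$ gives a variety $T$ for which the composite
\[
M(T)\to M(Z)^\vee\tw{q+c}\to(M\{c\})^\vee\tw{q+c}=M^\vee\tw q[c]
\]
is surjective on $H_{q+c}$. Take $D=M(T)[-c]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}
With finite coefficients, Suslin's conjecture follows from the norm residue theorem \cite{V3}. So it suffices to treat rational coefficients (see \cite[\S2.1]{Be}). Let $X$ be smooth. We must show that $E^q(X)\to M(X)^\vee\tw q$ is surjective on $H_m$ for $m\ge q$, and injective for $m\ge q-1$. Recall that every map from an effective motive to the target lifts uniquely to $E^q(X)$. Surjectivity therefore follows from Lemma \ref{lem:stable}, applied to $M(X)[m-q]$.

Let $m\ge q-1$, and let $\alpha\in H_m(E^q(X))$ be in the kernel. By Proposition \ref{prop:real}(1), $\alpha$ is the image of a class $\gamma\in H_m(T)$ under a morphism $M(T)\to E^q(X)$, where $\dim T\le m$. Let $F$ be the fiber of $M(T)\to M(X)^\vee\tw q$. Then $\gamma$ lifts to a class $\tilde\gamma\in H_m(F)$. The motive $M=F^\vee\tw q[m-q]$ sits in a triangle
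\[
M(T)^\vee\tw m\{q-m\}\to M\to M(X)[m-q+1].
\]
By Lemma \ref{lem:cells}(2) and the inequality $m-q+1\ge0$, the motive $M\{c\}$ is connective for large $c$. Since $M^\vee\tw q=F[q-m]$, Lemma \ref{lem:stable} shows that $\tilde\gamma$ is in the image of a morphism $D\to F$ with $D$ effective. The composite $D\to F\to M(T)\to E^q(X)$ lifts the zero map to $M(X)^\vee\tw q$, so it is zero. Hence $\alpha=0$. \qed

\begin{remk}
The proof uses only the weaker form of (S) in which $M(T)$ is replaced by an arbitrary effective motive. Theorem \ref{thm:1} uses that $T$ is a variety, through the dimension bound of Proposition \ref{prop:bound}.
\end{remk}

\section{Smash-nilpotence}\label{sec:nil}

We now assume Suslin's conjecture and finite-dimensionality. The standard conjectures hold by Corollary \ref{cor:std}, so \S\ref{sec:pure} applies. We descend on the dimension of a cycle, in the spirit of the filtrations of Nori \cite{No} and Friedlander \cite{Fr}. The descent ends at cycles on odd motives, which are smash-nilpotent by the argument of \cite{Ki} and \cite{KS}.

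\subsection{Factoring through Chow motives}

\begin{lem}\label{lem:chow}
Let $P$ be a Chow motive. Let $z$ be a composite $\Q\tw r\xrightarrow{a}N\xrightarrow{b}P$, where $N$ is built from cells and $a$ is homologically trivial. Then $z$ factors through a homologically trivial morphism $\Q\tw r\to N_0$.
\end{lem}

\begin{proof}
Let $\rho:N_{\le0}\to N_0$ be the projection. By \eqref{eq:neg}, $a$ lifts to $a':\Q\tw r\to N_{\le0}$, and the restriction of $b$ to $N_{\le0}$ equals $b'\rho$ for some $b'$. Let $\partial$ be the composite $N_1\to N_{\ge1}[-1]\to N_{\le0}\to N_0$. Then $b'\partial=0$. As $a$ is homologically trivial, the class of $\rho a'$ is in the image of $H_{2r}(N_{\ge1}[-1])$. By weights, this image equals $\partial H_{2r}(N_1)$. Semisimplicity gives $c:\Q\tw r\to N_1$ with $\rho a'-\partial c$ homologically trivial, and $z=b'(\rho a'-\partial c)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:3}}
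Numerical and homological equivalence agree. Smash-nilpotent morphisms of Chow motives are stable under sums and compositions. We show by induction on $r$ that a homologically trivial $r$-cycle $z$ on a smooth projective variety $X$ is smash-nilpotent. The case $r<0$ is trivial.

There is a closed subvariety $V\subset X$ of dimension at most $2r+1$, containing $|z|$, such that $H_{2r}(V)\to H_{2r}(X)$ is injective. To find it, start with $V=X$. While $\dim V>2r+1$, remove a smooth affine open set $U$ that is disjoint from $|z|$ and dense in the union of the top-dimensional components. This preserves injectivity, since $H^{\rm BM}_{2r+1}(U)=0$. Apply Lemma \ref{lem:chow} to $N=M(V)$, with the cells of Lemma \ref{lem:cells}(1). We are reduced to a homologically trivial morphism $z:\Q\tw r\to P$, where $P\in\Chow_{\le2r+1}$ is pure of some degree $k$.

If $k>2r+1$, then $P$ is divisible by Lemma \ref{lem:pure}(2), and the induction hypothesis applies to $z\tw{-1}$. If $k=2r+1$, then $z^{\otimes\nu}$ factors through $\mathrm{Sym}^\nu P$, which is zero for large $\nu$. If $k=0$, then $P$ is a sum of copies of $\Q$, and $z=0$.

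Finally, let $1\le k\le2r$. By Lemma \ref{lem:pure}(1), $P$ is a summand of $M(Y)=M(Y)^\vee\tw k$, where $Y$ is smooth and projective of pure dimension $k$. Then $z\tw{-1}$ lifts to a morphism $\Q\tw{r-1}\to E^{k-1}(Y)$. Its homology class lies in the kernel of the cycle map on $L^{k-1}H^{2k-2r}(Y)_\Q$. Since $2k-2r\le k$, this kernel is zero by Suslin's conjecture. As $E^{k-1}(Y)$ is a filtered colimit of compact effective motives, $z\tw{-1}$ factors through a homologically trivial morphism to one of them. By Lemma \ref{lem:chow}, it factors through a homologically trivial $(r-1)$-cycle, and the induction hypothesis applies. \qed

\end{document}
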